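# A closed formula for the global coefficients in Arthur's trace formula for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute every unipotent global coefficient in the fine geometric expansion of Arthur's trace formula for $\mathrm{GL}_n$ over a number field. The answer is a finite sum, over hypertrees, of products of logarithmic derivatives of the partial Dedekind zeta function. We deduce Matz's conjecture on the size of the coefficients, and we determine their exact order of growth in the set of places.

## 1. Introduction

Let $F$ be a number field of degree $d$ and absolute discriminant $D$. Let $S$ be a finite set of places containing the archimedean ones, and let $G=\mathrm{GL}_n$. Arthur [A85] defines global coefficients by the expansion

$$J_{\rm unip}(f_S\otimes \mathbf 1_{K^S})=\sum_L\frac{|W^L|}{|W^G|}\sum_{\mathcal V}a^L(\mathcal V,S)\,J_L(\mathcal V,f_S). \tag{1}$$

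Here $L$ runs over the Levi subgroups containing the diagonal torus, and $\mathcal V$ runs over the unipotent classes of $L$. The coefficients are multiplicative over the blocks of $L$ [Ma, §4], so it suffices to treat $L=G$.

For a partition $\nu=(n_1\ge\dots\ge n_r)$ of $n$, put $M_\nu=\prod\mathrm{GL}_{n_i}$. Let $\mathcal V_\nu$ be the class induced from the trivial class of $M_\nu$; its Jordan type is the transpose of $\nu$. Every unipotent class has this form. Put

$$\operatorname{vol}(M_\nu)=\operatorname{vol}\big(M_\nu(F)\backslash M_\nu(\mathbb A)^1\big),\qquad \alpha(\nu,S)=\frac{a^G(\mathcal V_\nu,S)}{\operatorname{vol}(M_\nu)}.$$

### Previous results

Let $\zeta_v$ be the local zeta factor at $v$, and set

$$\Sigma_k(S)=\sum_{s_v\ge0,\ \sum s_v\le k}\ \prod_{v\in S_{\rm fin}}\left|\frac{\zeta_v^{(s_v)}(1)}{\zeta_v(1)}\right|.$$

Matz [Ma, Theorem 1.1] proved that $a^G(\mathcal V_\nu,S)\ll_{n,d}D^\kappa\Sigma_{n-1}(S)$ for some $\kappa=\kappa(n,d)$. She conjectured that every $\kappa>0$ works, both for $a^G$ and for $\alpha$ [Ma, Conjecture 1.3].

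Chaudouard computed the coefficients when the $n_i$ are pairwise distinct [C17], and when they are all equal [C18]. Formulas are also known for $n\le3$ (see [Fl], [HW]), and the recent preprint [WCZP] treats $n=4$. I know of no earlier formula for general $\nu$, and no earlier proof of the conjecture.

### New results

Put $\zeta^S=\prod_{v\notin S}\zeta_v$ and $\epsilon_S=\log|2|_S\in[0,d\log 2]$. The constant $\epsilon_S$ comes from Arthur's normalisation of the local integrals. It vanishes if $S$ contains the places above $2$. Define

$$\ell^S_1(t)=\log\big(t\,\zeta^S(1+t)\big)-\epsilon_St,\qquad \ell_j^S(t)=\log\zeta^S(j+t)-\epsilon_St\quad(j\ge2),$$

and let $\gamma_{j,p}$ be the $p$-th derivative of $\ell_j^S$ at $0$.

A *hypertree* on a finite set $B$ is a collection of subsets $e\subset B$ with $|e|\ge2$ which connects $B$ and satisfies $\sum_e(|e|-1)=|B|-1$. On a singleton, the only hypertree is the empty one. For $e\subset I=\{1,\dots,r\}$, put $e^+=\max_{i\in e}n_i$ and $e^-=\min_{i\in e}n_i$. Let $\operatorname{aut}\nu$ be the product of the factorials of the multiplicities of the parts of $\nu$.

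**Theorem A.** *With the normalisations of §2, for all $F$, $S$ and $\nu$,*

$$\boxed{\ a^G(\mathcal V_\nu,S)=\frac{\operatorname{vol}(M_\nu)}{\operatorname{aut}\nu}\sum_{\mathcal T\text{ hypertree on }I}\ \prod_{e\in\mathcal T}\ \sum_{j=e^+-e^-+1}^{e^+}\gamma_{j,|e|-1}.\ }$$

For example,

$$\alpha(1,1)=\tfrac12\gamma_{1,1},\qquad \alpha(2,1)=\gamma_{2,1},\qquad \alpha(1,1,1)=\tfrac16(3\gamma_{1,1}^2+\gamma_{1,2}),$$

$$\alpha(2,1,1)=\tfrac12(\gamma_{2,1}^2+\gamma_{2,2})+\gamma_{1,1}\gamma_{2,1}.$$

Up to normalisation, the first three values agree with [HW], and the values for $(3,1)$ and $(1,1,1,1)$ agree with [WCZP]. The value stated in [WCZP] for $(2,1,1)$ has no term $\gamma_{1,1}\gamma_{2,1}$. In our normalisation, a term unbounded in $S$ is forced by comparing (1) for $S$ and for $S\cup\{v\}$.

To state the bounds, let $r'$ be the number of distinct parts of $\nu$, and put

$$\delta=r-r'\le n-1,\qquad \rho_F=\operatorname{res}_{s=1}\zeta_F(s),\qquad \mathcal L=\log 3D.$$

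Put $\mathcal L^*=\mathcal L+(1-\beta)^{-1}$ if $\zeta_F$ has a real zero $\beta\ge1-1/(4\mathcal L)$, and $\mathcal L^*=\mathcal L$ otherwise. There is at most one such zero.

**Theorem B.** *The following bounds hold, with effective constants depending only on $n$ and $d$:*

$$|\alpha(\nu,S)|\ll\sum_{k=0}^\delta(\mathcal L^*)^{\delta-k}\,\Sigma_k(S),\qquad \rho_F^{\,r}\,|\alpha(\nu,S)|\ll\mathcal L^{r(d-1)}\sum_{k=0}^\delta\mathcal L^{\delta-k}\,\Sigma_k(S),$$

*and $\Sigma_k(S)\ll\log^k(2+|S|)$ for $k\le n$. The exponent $\delta$ is optimal: for every $F$ and $\nu$ there is a sequence of sets $S$ with $|S|\to\infty$ along which $|\alpha(\nu,S)|\gg(\log|S|)^\delta$.*

**Corollary C.** *Both parts of [Ma, Conjecture 1.3] hold. More precisely,*

$$\alpha(\nu,S)\ll_{n,d,\kappa}D^\kappa\,\Sigma_\delta(S)\qquad\text{for every }\kappa>0.$$

*If $\operatorname{vol}(\mathrm{GL}_m)=\rho_F\zeta_F(2)\cdots\zeta_F(m)$, the value used in [Ma], then, effectively,*

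$$a^G(\mathcal V_\nu,S)\ll_{n,d}(\log 3D)^{r(d-1)+\delta}\,\Sigma_\delta(S).$$

Non-unipotent coefficients are treated at the end of §7.

### Method

We evaluate both sides of (1) on one test function for each class. Globally, we truncate by the condition that all slopes are non-positive and then take a formal logarithm.

Several ideas come from the counting of Higgs bundles. Truncation by slopes goes back to Chaudouard and Laumon [CL]; see also [C18]. The reduction to the kernel of the nilpotent element follows Schiffmann [Sc]. That the resulting complicated factor should drop out is suggested by Mellit's work [Me]; here it follows from a doubling argument (Lemma 3). The cumulant calculus is that of the classical Mayer expansion.

## 2. Normalisations

Give $\mathcal O_v$ volume $1$ at every finite place, and normalise the measure on $F_\infty$ so that $\operatorname{vol}(F\backslash\mathbb A)=1$. This fixes measures on unipotent radicals. Let $K=\prod K_v$ be the standard maximal compact subgroup, with its probability measure. A Haar measure on $\mathbb A^\times$ then determines measures on all Levi subgroups by the Iwasawa decomposition.

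For $L$ with $l$ blocks, identify $\mathfrak a_L$ with $\mathbb R^l$ by $H_L(m)=(\log|\det m_i|)_i$. In $\mathfrak a_L$ and in $\mathfrak a_L^{L'}$, the integral points have covolume $1$.

Write $M=M_\nu$. Let $P=MN$ be the standard parabolic subgroup and $\mathfrak n=\operatorname{Lie}N$. The invariant measure on $\mathcal V_\nu(F_S)$ is $\int_{K_S}\int_{N(F_S)}f(k^{-1}uk)\,du\,dk$, and likewise in Levi subgroups.

Other conventions have the following effects.

* If the Haar measures on the groups $\mathrm{GL}_m(\mathbb A)$ are rescaled, and the orbital measures are rescaled like the measure on $M\backslash G$, then $\alpha$ is unchanged.
* Euclidean measures on the spaces $\mathfrak a_L$ multiply $\alpha$ by $(n/\prod n_i)^{1/2}$.
* The self-dual measure on $F_S$ is ours times a constant $\ge1$. Using it on $\mathcal V_\nu$ can only decrease $|\alpha|$.
* If the factor $|a^\beta-a^{-\beta}|$ in §4 is replaced by $|a^\beta-1|$, the results hold with $\epsilon_S=0$.

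The volume in Corollary C is the one stated in [Ma, §2]. The Iwasawa measure built from self-dual measures gives an additional factor $\asymp D^{m(m-1)/4}$. With that factor, the conjectured bound on $a^G$ would fail already for the trivial class. The statements about $\alpha$ do not depend on this choice.

For $B\subset I$, put $\nu_B=(n_i)_{i\in B}$. Set partitions $\pi$ of $I$ correspond to Levi subgroups $L_\pi\supset M$. Let $\mathcal V_\pi=\prod_{B\in\pi}\mathcal V_{\nu_B}\subset L_\pi$.

We use Arthur's class-by-class form of (1) [A85, Theorem 4.2 and §8]. With his truncation function $F^G(g,T)$, the integral

$$\int_{G(F)\backslash G(\mathbb A)^1}F^G(g,T)\sum_{u\in\mathcal V_\nu(F)}f(g^{-1}ug)\,dg$$

is asymptotic to a polynomial in $T$. Its value $J_\nu(f)$ at $T=0$ is the sum of those terms of (1) for which $\mathcal V$ induces $\mathcal V_\nu$.

There are $|W^G|/(|W^M|\operatorname{aut}\nu)$ Weyl conjugates of $M$. The number of them which lie in $L_\pi$ and induce $\mathcal V_\pi$ is $|W^{L_\pi}|/(|W^M|\prod_{B\in\pi}\operatorname{aut}\nu_B)$. Hence

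$$\frac{\operatorname{aut}\nu}{\operatorname{vol}(M)}J_\nu(f)=\sum_\pi\Big(\prod_{B\in\pi}\operatorname{aut}(\nu_B)\,\alpha(\nu_B,S)\Big)J_{L_\pi}(\mathcal V_\pi,f_S). \tag{2}$$

## 3. Cumulants and hypertrees

For a function $w$ on subsets of $I$ of size at least $2$, put

$$\mathsf T_w(B)=\sum_{\mathcal T\text{ hypertree on }B}\ \prod_{e\in\mathcal T}w(e),\qquad \mathsf T_w(\pi)=\prod_{B\in\pi}\mathsf T_w(B).$$

Write $\pi\perp\pi'$ if the blocks of $\pi$ and $\pi'$ together connect $I$ and $|\pi|+|\pi'|=|I|+1$. Colouring the edges of a hypertree with two colours, and taking the components of each colour, gives

$$\mathsf T_{w+w'}(I)=\sum_{\pi\perp\pi'}\mathsf T_w(\pi)\,\mathsf T_{w'}(\pi'). \tag{3}$$

For a family $(c_B)_{B\subset I}$ with $c_\emptyset=1$, define *cumulants* by

$$\log\sum_Bc_By^B=\sum_{B\ne\emptyset}\operatorname{cum}_B(c)\,y^B\qquad\text{in }\mathbb R[y_i]/(y_i^2).$$

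Thus $\operatorname{cum}_B(c)=\sum\frac{(-1)^{l-1}}{l}c_{B_1}\cdots c_{B_l}$, summed over the ordered set partitions of $B$. If all $c_B$ are positive, put

$$\operatorname{dif}_B(c)=\sum_{C\subset B}(-1)^{|B\setminus C|}\log c_C.$$

**Lemma 1.** *Let the $c_B(s)$ be positive, with $c_{\{i\}}(s)\to1$ as $s\downarrow0$. The following are equivalent.*

1. *The limit $w(B)=\lim s^{1-|B|}\operatorname{dif}_B(c)$ exists for all $B$ with $|B|\ge2$.*
2. *The limit $\lim s^{1-|B|}\operatorname{cum}_B(c)$ exists for all $B$ with $|B|\ge2$.*

*In that case the second limit equals $\mathsf T_w(B)$, and every $c_B$ tends to $1$.*

We then say that $c$ *has type* $w$. By the first condition, types add under products and subtract under quotients.

*Proof.* Put $u_e=\exp(\operatorname{dif}_e)-1$ for $|e|\ge2$. Then $c_B=\prod_{i\in B}c_{\{i\}}\prod_{e\subset B}(1+u_e)$. Expanding and sorting by connected components gives

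$$\operatorname{cum}_B(c)=\prod_{i\in B}c_{\{i\}}\sum_{\mathcal H}\prod_{e\in\mathcal H}u_e,$$

where $\mathcal H$ runs over the collections of subsets connecting $B$. Each such collection has $\sum(|e|-1)\ge|B|-1$, with equality exactly for hypertrees.

Suppose inductively that $u_e=(w(e)+o(1))s^{|e|-1}$ for $e\subsetneq B$. The collections containing $B$ contribute $u_B(1+o(1))$. The others contribute $s^{|B|-1}$ times the sum over the hypertrees other than $\{B\}$, up to $o(s^{|B|-1})$. Finally, $u_B\sim\operatorname{dif}_B$ if either tends to $0$. This proves both implications and the formula. ∎

Let $\ell=(\ell_j)_{j\ge1}$ be a sequence of real analytic germs at $0$. Put $m_{ik}=\#\{j>i:n_j\ge k\}$ and

$$\Xi_\nu[\ell](s)=\exp\sum_{i=1}^r\sum_{k=1}^{n_i}\big(\ell_{n_i-k+1}(sm_{ik})-\ell_{n_i-k+1}(0)\big),$$

$$w[\ell](e)=\sum_{j=e^+-e^-+1}^{e^+}\ell_j^{(|e|-1)}(0).$$

**Lemma 2.** *The family $B\mapsto\Xi_{\nu_B}[\ell]$ has type $w[\ell]$.*

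*Proof.* Regard the summand $(i,k)$ as a function of $B\subset e$, equal to zero if $i\notin B$. It contributes to $\operatorname{dif}_e$ only if it depends on the membership in $B$ of every element of $e$. This requires $i=\min e$ and $k\le e^-$. Then $n_i=e^+$, and the contribution is the finite difference of $\ell_{e^+-k+1}$ at $0$, of order $|e|-1$ and step $s$. ∎

Let $\nu\cup\nu$ be the partition obtained by doubling every multiplicity in $\nu$.

**Lemma 3.** *Let $H_\nu(s)>0$ be given for all partitions $\nu$, with $H_{\nu\cup\nu}(s)=H_\nu(2s)$. If every family $B\mapsto H_{\nu_B}$ has a type, then all these types are zero.*

*Proof.* Index the parts of $\nu\cup\nu$ by $I\times\{1,2\}$. Möbius inversion gives

$$\operatorname{dif}_e(2s)=\sum_{\tilde e}\operatorname{dif}_{\tilde e}(s),$$

where $\tilde e$ runs over the subsets of $e\times\{1,2\}$ projecting onto $e$. Exactly $2^{|e|}$ of them have size $|e|$, and each of these contributes $\operatorname{dif}_e(s)$. The larger ones contribute $O(s^{|e|})$. Hence $2^{|e|-1}w(e)=2^{|e|}w(e)$. ∎

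We use three sequences of germs. The first is $\ell^S$. The others are

$$\ell_{S,j}(t)=\sum_{v\in S}\log\zeta_v(j+t)+\epsilon_St,\qquad \hat\ell=\ell^S+\ell_S,$$

where $\zeta_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\zeta_{\mathbb C}(s)=(2\pi)^{-s}\Gamma(s)$. Write $w^S$, $w_S$ and $\hat w=w^S+w_S$ for the corresponding weights. Theorem A asserts that $\operatorname{aut}(\nu)\,\alpha(\nu,S)=\mathsf T_{w^S}(I)$.

## 4. The local integrals

Write $F^n=\bigoplus V_i$ with $\dim V_i=n_i$. Let $\mathbf e_B$ be the wedge of the standard basis of $V_B=\bigoplus_{i\in B}V_i$. On exterior powers, $\|\cdot\|_v$ is the maximum norm, the Euclidean norm, or the square of the Hermitian norm, according as $v$ is finite, real or complex. Put $\|\cdot\|_S=\prod_{v\in S}\|\cdot\|_v$.

In the same three cases, define $\Phi_v$ on matrices to be the characteristic function of the integral matrices, $\exp(-\pi\sum x_{ij}^2)$, or $\exp(-2\pi\sum x_{ij}\bar x_{ij})$. Call a random matrix *standard* if its density is proportional to $\Phi_v$. Let $\mathbb E_v$ denote expectation over standard $U\in\mathfrak n(F_v)$, and $\mathbb E$ the corresponding expectation on $\mathfrak n(F_S)$.

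Writing $U_{ij}:V_j\to V_i$ for the blocks of $U$, put

$$\Delta_v(U)=\prod_{j=2}^r\big\|\wedge^{n_j}(U_{12}U_{23}\cdots U_{j-1,j})\big\|_v.$$

**Lemma 4.** *For $s\ge0$,*

$$\mathbb E_v\Delta_v^s=\prod_{i=1}^r\prod_{k=1}^{n_i}\frac{\zeta_v(n_i-k+1+sm_{ik})}{\zeta_v(n_i-k+1)}.$$

*Proof.* A standard vector $\xi\in F_v^m$ satisfies $\mathbb E\|\xi\|_v^s=\zeta_v(m+s)/\zeta_v(m)$. Reduce a standard $m\times m'$ matrix, with $m\ge m'$, column by column. This writes it as an element of the maximal compact subgroup times an upper triangular matrix. The absolute values of the diagonal entries are independent, and the $k$-th is distributed as the norm of a standard vector in $F_v^{m-k+1}$.

Starting with $k_r=1$, write $U_{i,i+1}k_{i+1}=k_ib_i$ in this way for $i=r-1,\dots,1$. The matrices $U_{i,i+1}k_{i+1}$ are independent and standard. Moreover $\Delta_v=\prod_{i,k}|(b_i)_{kk}|_v^{m_{ik}}$. The formula follows. ∎

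### Weights

Consider set functions $z:2^I\to\mathbb R$ with $z(\emptyset)=0$. We identify $h\in\mathbb R^I=\mathfrak a_M$ with the additive function $h(B)=\sum_{i\in B}h_i$.

A parabolic subgroup $P'\in\mathcal P(M)$ is an ordering of $I$. Let $Y_{P'}(z)$ be the additive function which agrees with $z$ on the initial segments of that ordering. The functions $e^{\lambda(Y_{P'}(z))}$ form a $(G,M)$-family. Let $v_\pi(z)$ be the number which Arthur attaches to this family and to $L_\pi$. It is a polynomial of degree $|\pi|-1$ in the values of $z$ on unions of blocks of $\pi$. Adding an additive function to $z$ does not change it.

For $x\in G(F_S)$, put $z_x(B)=\log\|x^{-1}\mathbf e_B\|_S$. Then $Y_{P'}(z_x)=-H_{P'}(x)$, so $v_\pi(z_x)$ is Arthur's weight $v_{L_\pi}(x)$. The function $z_x$ is submodular, and $v_M(x)$ is the volume of the polytope

$$\{h:\ h(B)\le z_x(B)\text{ for all }B,\ h(I)=z_x(I)\}.$$

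Regard $a=(a_i)\in F_S^I$ as a block scalar matrix. For $U\in\mathfrak n(F_S)$, define

$$\omega_B(a,U)=\bigwedge_{j\in B}\Big(\prod_{i<j,\ i\notin B}(a+U-a_i)\Big)\mathbf e_{\{j\}},$$

$$z_{a,U}(B)=\log\|\omega_B(a,U)\|_S+\epsilon_S\sum_{i<j,\ i\notin B,\ j\in B}n_j.$$

Operators act on $\mathbf e_{\{j\}}$ through their exterior powers. Both expressions depend on $a$ only through the differences $a_i-a_j$.

Let $X_0\in\mathfrak n$ have the standard inclusions $F^{n_{i+1}}\subset F^{n_i}$ as its superdiagonal blocks, and all other blocks zero. Then $\omega_B(0,X_0)$ is a wedge of distinct basis vectors. So $\omega_B(0,\cdot)$ is a non-zero homogeneous polynomial map.

The logarithms of the absolute values of a compact family of non-zero polynomials of bounded degree have uniformly bounded moments against a Schwartz density (cf. [A88a, §7]). Therefore

$$z_{a,U}\to z_{0,U}\quad(a\to0)\quad\text{in every }L^p,\ p<\infty,\text{ for such a density.} \tag{4}$$

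Suppose that $a$ is regular, meaning that all $a_i-a_j$ with $i\neq j$ are invertible. Write $a+U=x^{-1}ax$ with $x\in N(F_S)$. For $j\in B$ and $\xi\in V_j$,

$$\prod_{i<j,\ i\notin B}(a-a_i)\,x\xi\ \in\ \prod_{i<j,\ i\notin B}(a_j-a_i)\,\xi+\sum_{i<j,\ i\in B}V_i.$$

Taking wedge products, we obtain

$$z_{a,U}(B)=z_x(B)+\sum_{i<j,\ i\notin B,\ j\in B}b_{ij},\qquad b_{ij}=n_j\big(\log|a_j-a_i|_S+\epsilon_S\big). \tag{5}$$

The next lemma is a variant of Chaudouard's description of unipotent weighted orbital integrals [C17].

**Lemma 5.** *If $f_S$ is invariant under conjugation by $K_S$, then*

$$J_{L_\pi}(\mathcal V_\pi,f_S)=\int_{\mathfrak n(F_S)}f_S(1+U)\,v_\pi(z_{0,U})\,dU.$$

*Proof.* Put $L=L_\pi$ and take $u\in\mathcal V_\pi$. By definition [A88a, §§3–5], the left side is a limit of weighted orbital integrals of $au$, as $a\to1$ through regular elements of the centre of $L$. The weight comes from the $(G,L)$-family

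$$e^{-\lambda(H_Q(x))}\prod_\beta|a^\beta-a^{-\beta}|_S^{\rho_\beta\lambda(\beta^\vee)/2},\qquad Q\in\mathcal P(L).$$

Here $\beta$ runs over the roots of $Q$, and $\rho_\beta$ is the unique constant for which the limit exists in the corresponding rank-one situation.

For $a$ central in $M$, consider the measure

$$f_S\mapsto\delta_{P'}(a)^{1/2}\int_{K_S}\int_{N_{P'}(F_S)}f_S(k^{-1}au'k)\,du'\,dk.$$

If $a$ is regular, this is the normalised orbital measure of $a$ for every $P'\in\mathcal P(M)$. By continuity it is always independent of $P'$. Now let $a$ be regular in the centre of $L$. Choosing $P'$ inside an element of $\mathcal P(L)$ identifies the measure with the normalised orbital measure of $au$. Choosing $P'=P$ expresses it as $(1+o(1))\int f_S(a+U)\,dU$.

Let $\operatorname{pr}_B$ denote the spectral projection for the eigenvalues $a_i$, $i\in B$. Define

$$x^{-1}=\sum_{B\in\pi}\operatorname{pr}_B(a+U)\operatorname{pr}_B(a)\in N(F_S).$$

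Then $x(a+U)x^{-1}\in L$. The element $x$ depends continuously on $a$ in a neighbourhood in the centre of $M$. So (5) remains true on unions of blocks of $\pi$.

Let $\beta$ correspond to two blocks $B,B'$. For $i\in B$ and $j\in B'$ we have

$$\log|a^\beta-a^{-\beta}|_S=\log|a_i-a_j|_S+\epsilon_S+o(1).$$

Applied to $\mathrm{GL}(V_{B\cup B'})$, (4) and (5) show that $\rho_\beta=\sum_{i\in B,\,j\in B'}\min(n_i,n_j)$, where $\beta^\vee$ is the primitive integral coroot. Hence Arthur's weight is $v_\pi(z_{a,U}+o(1))$, with $o(1)$ independent of $U$. The lemma follows from (4). ∎

**Proposition 6.** $\ \mathbb E\,v_\pi(z_{0,U})=\sum_{\pi'\perp\pi}\mathsf T_{w_S}(\pi')$.

*Proof.* Fix a small regular $a$. For $B\subset I$, let $z^B$ be the random set function $z_x$ for the group $\mathrm{GL}(V_B)$, where $a+U=x^{-1}ax$ and $U$ is standard. Let $t(B)$ be the expected volume of its polytope.

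*Step 1: independence.* For $C\subset B$, define the contraction of a set function by $(z/C)(C')=z(C\cup C')-z(C)$ for $C'\subset B\setminus C$.

We have $\Phi_S(a+U)=\Phi_S(a)\Phi_S(U)$. So, modulo additive functions, the law of $z^B$ comes from the probability measure proportional to $\Phi_S(x^{-1}ax)\,dx$ on the orbit of $a$. In particular it does not depend on the order of the blocks.

Order the blocks with $C$ first. Then $z^B|_C$ and $z^B/C$ are determined by the two diagonal blocks of $U$. Thus, modulo additive functions, they are independent, with the laws of $z^C$ and $z^{B\setminus C}$.

Let $\mu_B$ be the distribution of the supermodular function $\psi=h-z^B$, where $h\in\mathbb R^B$ has Lebesgue measure. We have shown that $\psi\mapsto(\psi|_C,\psi/C)$ sends $\mu_B$ to $\mu_C\otimes\mu_{B\setminus C}$.

*Step 2: volumes are cumulants.* Put

$$c_B(s)=\mathbb E\exp s\Big(\sum_{i\in B}z^B(\{i\})-z^B(B)\Big).$$

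Let $Z_B$, $Z_B^-$ and $Z_B^+$ be the integrals of $e^{s\psi(B)}d\mu_B$ over the following regions:

* for $Z_B$: $\psi(\{i\})\le0$ for all $i\in B$;
* for $Z_B^-$: $\psi(C)\le0$ for all $C\subset B$;
* for $Z_B^+$: $\psi(\{i\})\le0$ for all $i\in B$, and $\psi(C)<\psi(B)$ for all $C\subsetneq B$.

Direct integration gives $Z_B=s^{-|B|}c_B(s)$.

By supermodularity, $\psi$ has a smallest maximiser $C$. It is characterised by the conditions $\psi(C')<\psi(C)$ for $C'\subsetneq C$ and $\psi/C\le0$. For $i\notin C$ we then have $\psi(\{i\})\le(\psi/C)(\{i\})\le0$. Step 1 therefore gives $Z_B=\sum_CZ_C^+Z^-_{B\setminus C}$, and so

$$\operatorname{cum}_B(Z)=\operatorname{cum}_B(Z^+)+\operatorname{cum}_B(Z^-).$$

On the region defining $Z_B^+$ we have $z^B(B)-z^B(B\setminus\{i\})<h_i\le z^B(\{i\})$. For fixed $a$, the function $z^B$ grows at most logarithmically in $U$. Hence $Z^+_B=O(1)$ as $s\downarrow0$.

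Call $\psi(B)/|B|$ the slope of $\psi$. Call $\psi$ semistable if $\psi(C)\le|C|\psi(B)/|B|$ for all $C$. The usual Harder–Narasimhan argument gives a unique chain of subsets whose successive contractions are semistable with strictly decreasing slopes. One has $\psi\le0$ exactly when all these slopes are non-positive.

The map $\psi\mapsto\psi(B)$ sends the semistable part of $\mu_B$ to $t(B)$ times Lebesgue measure. Summing over the orders of the pieces, we get $Z^-_B=\sum_\pi\prod_{C\in\pi}t(C)/s$, where $\pi$ runs over the partitions of $B$. Thus $\operatorname{cum}_B(Z^-)=t(B)/s$, and

$$\operatorname{cum}_B(c)=t(B)s^{|B|-1}+O(s^{|B|}).$$

By Lemma 1, $c$ has a type $w_a$, and $t(B)=\mathsf T_{w_a}(B)$.

*Step 3: the limit $a\to0$.* Regard $b=(b_{ij})$ as a weight supported on pairs. The family $c_B(s)\prod_{i<j\in B}e^{sb_{ij}}$ has type $w_a+b$. By (5), its members are $\mathbb E\exp\big(s\sum_{j\in B}z_{a,U}(\{j\})\big)$, formed in $\mathrm{GL}(V_B)$.

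The type consists of Taylor coefficients at $s=0$, so it is a polynomial in the moments of these sums. By (4), it converges to its value at $a=0$. There the family is $\Xi_{\nu_B}[\ell_S]$, by Lemma 4 and the identity $\sum_{i,k}m_{ik}=\sum_{i<j}n_j$. Lemma 2 gives

$$w_a+b\to w_S\qquad(a\to0).$$

*Step 4: descent.* Arthur's descent and splitting formulas for $(G,M)$-families $\mathsf c,\mathsf c'$ [A88b, §7] read

$$\mathsf c_{L_\pi}=\sum_{\pi'\perp\pi}\mathsf c_M^{Q'},\qquad (\mathsf c\mathsf c')_M=\sum_{\pi\perp\pi'}\mathsf c_M^{Q}\,{\mathsf c'}_M^{Q'},$$

for suitable $Q\in\mathcal P(L_\pi)$ and $Q'\in\mathcal P(L_{\pi'})$. Indeed, $\mathfrak a_M^{L_\pi}\oplus\mathfrak a_M^{L_{\pi'}}=\mathfrak a_M^G$ exactly when $\pi\perp\pi'$. The same decomposition then holds for the integral lattices, so Arthur's constants equal $1$.

Say that $\mathsf c$ has weight $w$ if $\mathsf c_M^Q=\mathsf T_w(\pi)$ for all $\pi$ and all $Q\in\mathcal P(L_\pi)$. By the splitting formula, applied in each $L_\pi$, and by (3), weights add under products.

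By Steps 1 and 2, the family $\mathbb E\,e^{\lambda(Y_{P'}(z_x))}$ has weight $w_a$. Each additional summand in (5) gives the family of a segment, whose weight is $b_{ij}$ on $\{i,j\}$ and zero elsewhere. So $\mathbb E\,e^{\lambda(Y_{P'}(z_{a,U}))}$ has weight $w_a+b$. Descent gives

$$\mathbb E\,v_\pi(z_{a,U})=\sum_{\pi'\perp\pi}\mathsf T_{w_a+b}(\pi').$$

Now let $a\to0$. ∎

## 5. The global integral

In this section, implied constants may depend on everything except the variables $s$ and $t$.

### The test function

Write $\Phi_\infty=e^{-\pi q}$ and $d'=\dim_{\mathbb R}\mathfrak n(F_\infty)$. If $r>1$, choose $\phi\in C_c^\infty((-1,1))$ such that

$$\int_0^\infty\big(\phi(x)-e^{-\pi x}\big)x^{d'/2}(\log x)^j\,\frac{dx}{x}=0\qquad(0\le j\le r). \tag{6}$$

This is possible because the powers of $\log x$ are linearly independent on $(0,1)$. If $r=1$, require only that $\phi(0)=1$. On $\mathfrak{gl}_n(\mathbb A)$, put

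$$f(X)=c_0\,\phi(q(X_\infty))\prod_{v<\infty}\Phi_v(X_v),\qquad c_0^{-1}=\int_{\mathfrak n(F_\infty)}\Phi_\infty.$$

Multiply $f_S(g-1)$ by a cutoff in $\det g$ which equals $1$ near $1$. This gives a test function on the group, and we let $J_\nu$ denote the corresponding value of Arthur's distribution.

When $U_\infty$ is scaled by $t>0$, the weight $v_\pi(z_{0,U})$ is a polynomial in $\log t$ of degree less than $r$. By (6) and polar coordinates, we may therefore replace $\phi$ by the exponential in Lemma 5. Proposition 6 gives, for our test function,

$$J_{L_\pi}(\mathcal V_\pi,\cdot)=\sum_{\pi'\perp\pi}\mathsf T_{w_S}(\pi'). \tag{7}$$

### Slopes and kernels

An element $x\in\mathrm{GL}_m(F)\backslash\mathrm{GL}_m(\mathbb A)$ defines norms $\|x_v^{-1}\xi\|_v$ on $F^m$. A subspace with basis $\xi_1,\dots,\xi_k$ has degree $-\sum_v\log\|x_v^{-1}(\xi_1\wedge\dots\wedge\xi_k)\|_v$. Its slope is its degree divided by $k$. In particular $\deg x=\log|\det x|$.

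Let $\mu(x)$ be the slope of the whole space, and $\mu^+(x)$ the largest slope of a non-zero subspace. For a subspace $V'\subset V$, with the induced and quotient norms,

$$\mu^+(V')\le\mu^+(V)\le\max\big(\mu^+(V'),\mu^+(V/V')\big). \tag{8}$$

Let $E$ be the characteristic function of $\{\mu^+\le0\}$, and put $\iota=\mu^+-\mu$. On a Levi subgroup, $E$ is the product over the blocks and $\iota$ is the maximum over the blocks.

For a standard parabolic subgroup $Q$ with Levi component $L$, put

$$f_L(Y)=\int_{\mathfrak n_Q(\mathbb A)}f(Y+U)\,dU,\qquad \theta^L(m)=\sum_Yf_L(m^{-1}Ym).$$

The sum is over the nilpotent $Y\in\mathfrak l(F)$ whose class induces the class $\nu$. The function $f_L$ has the same shape as $f$, with a radial profile which depends only on $\dim\mathfrak n_Q$ and vanishes for $q\ge1$.

When $Q$ is a standard parabolic subgroup of $L$, we extend functions on $M_Q(\mathbb A)$ to $L(\mathbb A)$ by $\varphi(umk)=\delta_Q(m)\varphi(m)$. With Arthur's cone functions $\tau,\hat\tau$, define

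$$\mathcal K^{L,T}(m)=\sum_{Q\subset L}(-1)^{\dim\mathfrak a_Q^L}\sum_{\gamma\in Q(F)\backslash L(F)}\hat\tau_Q^L\big(H_Q(\gamma m)-T\big)\,\theta^{M_Q}(\gamma m),$$

and put $\mathcal K^L=\mathcal K^{L,0}$. The function $\mathcal K^L$ is invariant under the centre of $L(\mathbb A)$. The collection of all $\mathcal K^L$ is invariant under permutation of the blocks, because this is true of the $f_L$.

Write $[L]^1=L(F)\backslash L(\mathbb A)^1$. We use the following results of Chaudouard [C18, §3], which hold for every reductive group and every orbit.

* The function $\mathcal K^{L,T}$ is integrable on $[L]^1$ for all $T$, and its integral is a polynomial in $T$.
* For $T$ large in a closed cone inside the open positive chamber, there is $\eta>0$ with
$$\int_{[L]^1}\big|\mathcal K^{L,T}(m)-F^L(m,T)\theta^L(m)\big|\,dm\ll e^{-\eta\|T\|}. \tag{9}$$

In particular $J_\nu=\int_{[G]^1}\mathcal K^G$.

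**Lemma 7.** *For every $k\geq 0$, $\ \int_{[L]^1}\iota^k\,|\mathcal K^L|<\infty$.*

*Proof.* Let $T=tT_1$, with $T_1$ in the open positive chamber and $t$ large. By [A81, §2],

$$\mathcal K^L(m)=\sum_{Q\subset L}\ \sum_{\gamma\in Q(F)\backslash L(F)}\Gamma'_Q\big(H_Q(\gamma m)-T,-T\big)\,\mathcal K^{M_Q,T}(\gamma m).$$

The factor $\Gamma'_Q$ is uniformly bounded. It confines the projection of $H_Q$ to $\mathfrak a_Q^L$ to a ball of radius $O(t)$.

Write $\gamma m=um'k$. On the support of $\Gamma'_Q$, (8) gives $\iota(m)\le\iota(m')+O(t)$. Applied to a truncated Siegel set, (8) also gives $\iota(m')=O(t)$ whenever $F^{M_Q}(m',T)=1$. So, for a large constant $C$, only points with $F^{M_Q}(m',T)=0$ contribute when $\iota(m)>Ct$. Unfolding and using (9), we get

$$\int_{\iota>Ct}|\mathcal K^L|\ll t^ne^{-\eta't}$$

for some $\eta'>0$. This implies the lemma. ∎

For $s>0$, define

$$Z^L(s)=\int_{L(F)\backslash L(\mathbb A)}E(m)\,|\det m|^s\,\theta^L(m)\,dm.$$

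**Proposition 8.** *Let $L$ run over the standard Levi subgroups, and let $l$ be the number of blocks of $L$. As $s\downarrow0$,*

$$\sum_L\frac{(-1)^{l-1}}{l}Z^L(s)=\frac{J_\nu}{s}+O(1).$$

*Proof.* Langlands' combinatorial lemma inverts the definition of $\mathcal K$:

$$\theta^L(m)=\sum_{Q\subset L}\ \sum_{\gamma\in Q(F)\backslash L(F)}\tau_Q^L\big(H_Q(\gamma m)\big)\,\mathcal K^{M_Q}(\gamma m).$$

Let $\Omega(x_1,\dots,x_k)\in[0,1]$ be the average of $E(u\operatorname{diag}(x_1,\dots,x_k))$ over the adelic quotient of the upper block unipotent group. By (8):

(a) $\Omega(x_1,\dots,x_k)=0$ unless $E(x_1)=1$.

(b) If $E(x_k)=1$, then $\Omega(x_1,\dots,x_k)=\Omega(x_1,\dots,x_{k-1})$. The value of $\Omega$ on the empty tuple is $1$.

Insert the inversion formula into $Z^L$ and unfold. The term of $Q$ is an integral over $x=(x_1,\dots,x_k)\in M_Q(F)\backslash M_Q(\mathbb A)$ against $|\det x|^s\mathcal K^{M_Q}(x)\,dx$. The blocks of $L$ divide $\{1,\dots,k\}$ into intervals. Each interval contributes a factor $\Omega$, and the condition that the slopes $\mu(x_i)$ decrease along it. By (a), all slopes are then non-positive. So the integral converges absolutely.

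Now sum over $L$ and $Q$ with $k$ fixed, and average over the permutations of $x_1,\dots,x_k$, using the symmetry of $\mathcal K$. If the slopes are distinct, each ordered set partition of $\{1,\dots,k\}$ arises exactly once. The left side of the proposition therefore equals

$$\sum_{L'}\frac1{k!}\int_{L'(F)\backslash L'(\mathbb A)}\operatorname{cum}_{\{1,\dots,k\}}\big(B\mapsto\Omega(x_B)\big)\,|\det x|^s\,\mathcal K^{L'}(x)\,dx.$$

Here $L'$ is standard with $k$ blocks, and $x_B$ lists the $x_i$, $i\in B$, in order of decreasing slope.

Suppose that $k\ge2$, and let $x_j$ have the smallest slope. If $E(x_j)=1$, then by (b) the generating function factors as $(1+y_j)$ times a function of the other variables. So the cumulant vanishes. By (a), it also vanishes if some slope is positive. The cumulant is thus bounded and supported where

$$-\iota(x)\le\mu(x_i)\le0\qquad\text{for all }i.$$

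By Lemma 7, these terms are $O(1)$.

The term $k=1$ equals $s^{-1}\int_{[G]^1}e^{-sn\iota}\mathcal K^G$. By Lemma 7 again, this is $J_\nu/s+O(1)$. ∎

### Evaluation of the truncated integrals

Let $R\subset\mathrm{GL}_{n_1}$ be the stabiliser of the flag $F^{n_r}\subset\dots\subset F^{n_1}$. For $p\in R$, let $p_i$ be its restriction to $F^{n_i}$. Use the measure $dp=du\,dm$ for $p=um\in N_RM_R$, and put

$$\mathcal A_\nu(s)=\int_{R(F)\backslash R(\mathbb A)}E(p)\prod_{i=1}^r|\det p_i|^s\,dp.$$

The group $R$ depends only on the set of distinct parts of $\nu$. Also, $E(p)=1$ forces $|\det p_i|\le1$ for all $i$. Hence

$$0<\mathcal A_\nu(s)\ll s^{-r'},\qquad \mathcal A_{\nu\cup\nu}(s)=\mathcal A_\nu(2s). \tag{10}$$

We need nothing else about this integral.

**Proposition 9.** *There are constants $C_\nu>0$, one for each partition, such that the functions*

$$Z_\nu(s)=C_\nu\,s^{r'-r}\,\mathcal A_\nu(s)\,\Xi_\nu[\hat\ell](s)$$

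*satisfy*

$$Z^L(s)=\sum Z_{\nu^1}(s)\cdots Z_{\nu^l}(s)+O(1)\qquad(s\downarrow0).$$

*The sum is over the tuples of partitions of the block sizes of $L$ whose union is $\nu$.*

*Proof.* First take $L=G$. The same computation with $|f|$ in place of $f$ justifies all rearrangements.

Grade $\mathfrak n=\bigoplus_{j\ge1}\mathfrak n_j$ by block superdiagonals. Let $\mathfrak n_1^\circ\subset\mathfrak n_1$ be the set where all $X_{i,i+1}$ are injective. The elements of the class $\nu$ whose flag of iterated kernels is the standard flag of $P$ form the set $\mathfrak n_1^\circ+\mathfrak n_{\ge2}$. So $Z^G$ unfolds to an integral over $P(F)\backslash G(\mathbb A)$ of a sum over this set. Write $g=umk$.

If $f(g^{-1}Xg)\ne0$, then $X$ does not increase norms at any place. The injections $X^{j-1}:\ker X^j/\ker X^{j-1}\to\ker X$ therefore do not decrease the degrees of subspaces. By (8), it follows that $E(g)=E(m_1)$.

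For $X\in\mathfrak n_1^\circ$ and $Y\in\mathfrak n_j$,

$$[X,Y]_{i,i+j+1}=X_{i,i+1}Y_{i+1,i+j+1}-Y_{i,i+j}X_{i+j,i+j+1}.$$

Solving by descending induction on $i$ shows that $[X,\mathfrak n_j]=\mathfrak n_{j+1}$. Hence $N$ acts transitively on $X+\mathfrak n_{\ge2}$, on both rational and adelic points, and it preserves Lebesgue measure. The integral over $N(F)\backslash N(\mathbb A)$ and the sum over $\mathfrak n_{\ge2}(F)$ thus combine into an integral over $\mathfrak n_{\ge2}(\mathbb A)$.

The group $M(F)$ acts transitively on $\mathfrak n_1^\circ(F)$. The stabiliser of $X_0$ is $R$, embedded by $p\mapsto(p_i)_i$. Put $\bar f(X)=\int_{\mathfrak n_{\ge2}(\mathbb A)}f(X+U)\,dU$, and let

$$\chi(m)=\prod_{i<r}|\det m_i|^{n_{i+1}}|\det m_{i+1}|^{-n_i}$$

be the modulus of the action on $\mathfrak n_1$. We obtain

$$Z^G(s)=\int_{R(F)\backslash M(\mathbb A)}E(m_1)\,|\det m|^s\,\chi(m)^{-1}\,\bar f(m^{-1}X_0m)\,dm.$$

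From the formula for $\chi$ one reads off that $\chi|_R=\delta_R^{-1}$. Write $m=ph$, where $h_1$ lies in the maximal compact subgroup and $h_2,\dots,h_r$ are arbitrary. Then $dm=\delta_R(p)^{-1}dp\,dh$, so

$$Z^G(s)=\mathcal A_\nu(s)\int\bar f(h^{-1}X_0h)\,|\det h|^s\,\chi(h)^{-1}\,dh.$$

The last integral is a constant times an Euler product. Locally, integration over $h$ is the invariant integral of densities on $R\backslash M$. So the image of $\chi(h)^{-1}dh$ on the orbit $\mathfrak n_1^\circ(F_v)$ transforms like Lebesgue measure, and is a multiple of it. Moreover $|\det h|_v=\Delta_v(h^{-1}X_0h)$.

At a finite place, the local factor is therefore a multiple of $\mathbb E_v\Delta_v^s$. On its support all $h_i$ are integral. If the maximal compact subgroups have volume $1$, the factor thus tends to $1$ as $s\to\infty$. Lemma 4 now gives

$$Z^G(s)=C'_\nu\,\mathcal A_\nu(s)\prod_{m_{ik}>0}\zeta_F(n_i-k+1+sm_{ik})\int_{\mathfrak n(F_\infty)}f_\infty\,\Delta_\infty^s, \tag{11}$$

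with $C'_\nu>0$ independent of $\phi$.

Define $Z_\nu(s)$ by replacing the last integral in (11) by $\prod_{v|\infty}\mathbb E_v\Delta_v^s$. Exactly $r-r'$ of the zeta factors have a pole at $s=0$. So $Z_\nu$ has the stated form.

For general $L$ and a tuple $(\nu^1,\dots,\nu^l)$, perform the same computation in each block. Everything factors over the blocks except the archimedean integral. By the definition of $f_L$, that integral is

$$c_0\int\phi(q(U))\prod_{b=1}^l\Delta_\infty(U^b)^s\,dU,$$

where the $U^b$ are the diagonal blocks of $U$. It is taken over a nilradical of real dimension $d'$, and the product of the $\Delta_\infty$ is homogeneous. By (6) and polar coordinates, the integral is $1+O(s^{r+1})$ times its Gaussian counterpart. The latter is the product of the expectations for the individual blocks. Since $\prod_bZ_{\nu^b}(s)\ll s^{-r}$ by (10), the proposition follows. ∎

**Proposition 10.** $\ \operatorname{aut}(\nu)\,J_\nu/\operatorname{vol}(M_\nu)=\mathsf T_{\hat w}(I)$.

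*Proof.* Denote the left side by $j(\nu)$. For every partition, put

$$c_\nu(s)=s^r\operatorname{aut}(\nu)\,Z_\nu(s)/\operatorname{vol}(M_\nu).$$

A tuple $(\nu^1,\dots,\nu^l)$ with union $\nu$ comes from $\operatorname{aut}\nu/\prod_b\operatorname{aut}\nu^b$ ordered set partitions of $I$. Hence Propositions 8 and 9 give

$$\operatorname{cum}_I\big(B\mapsto c_{\nu_B}(s)\big)=j(\nu)s^{r-1}+O(s^r).$$

This holds for every partition of every integer. When $r=1$ we have $j(\nu)=f(0)=1$. By Lemma 1, each family $B\mapsto c_{\nu_B}$ has a type $w$, and $j(\nu)=\mathsf T_w(I)$.

By Lemma 2, the quotients $H_\nu=c_\nu/\Xi_\nu[\hat\ell]$ form families of type $w-\hat w$. Each $H_\nu(s)$ is a constant multiple of $s^{r'}\mathcal A_\nu(s)$ and tends to $1$. By (10), the ratio $H_{\nu\cup\nu}(s)/H_\nu(2s)$ is constant, and so equals $1$. Lemma 3 gives $w=\hat w$. ∎

## 6. Proof of Theorem A

By Proposition 10, (3) and (7), the left side of (2) for our test function is

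$$\mathsf T_{w^S+w_S}(I)=\sum_\pi\Big(\prod_{B\in\pi}\mathsf T_{w^S}(B)\Big)J_{L_\pi}(\mathcal V_\pi,\cdot).$$

Compare this with the right side of (2). By induction on $r$, the terms with $\pi\ne\{I\}$ agree. For $\pi=\{I\}$, the local integral equals $1$ by (7). Therefore $\operatorname{aut}(\nu)\,\alpha(\nu,S)=\mathsf T_{w^S}(I)$. ∎

## 7. Proofs of Theorem B and Corollary C

### Reduction to the point $1$

For $j\ge2$, the Euler product gives $\gamma_{j,p}\ll_{p,d}1$. The index $j=1$ occurs in $w^S(e)$ only if $n_i$ is constant on $e$. In a hypertree, the edges inside a set of $m$ vertices satisfy $\sum(|e|-1)\le m-1$. So the edges on which $n_i$ is constant satisfy $\sum(|e|-1)\le\delta$.

Write

$$\gamma_{1,p}=g_p+(-1)^{p-1}\sigma_p-\epsilon_S\mathbf 1_{p=1},$$

$$g_p=\frac{d^p}{dt^p}\log\big(t\zeta_F(1+t)\big)\Big|_{t=0},\qquad \sigma_p=\sum_{v\in S_{\rm fin}}\big|(\log\zeta_v)^{(p)}(1)\big|.$$

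Give $g_p$ and $\sigma_p$ weight $p$. By Theorem A, $\alpha(\nu,S)$ is a linear combination of monomials of weight at most $\delta$ in these quantities, with coefficients $O_{n,d}(1)$.

### Dependence on $S$

The power series

$$\prod_{v\in S_{\rm fin}}\frac{\zeta_v(1-t)}{\zeta_v(1)}=\exp\sum_{p\ge1}\sigma_p\frac{t^p}{p!}$$

has non-negative coefficients. Comparing them shows that $\Sigma_k(S)$ is comparable, with constants depending only on $k$, to the sum of the monomials of weight at most $k$ in the $\sigma_p$.

We have $\sigma_p\asymp\sum_{v\in S_{\rm fin}}(\log q_v)^p/q_v$, where $q_v$ is the size of the residue field. Split this sum at $q_v=x:=|S|+e^p$. The first part is $O(\log^px)$ by Mertens' estimate. The second part is at most $|S|(\log x)^p/x$. Hence $\Sigma_k(S)\ll\log^k(2+|S|)$.

### Dependence on $F$

Put $\Lambda(s)=D^{s/2}\prod_v\zeta_v(s)$. The Hadamard product gives

$$\frac{\Lambda'}{\Lambda}(s)+\frac1s+\frac1{s-1}=\sum_\varrho\frac1{s-\varrho},$$

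with conjugate zeros paired. At $s_0=1+1/\mathcal L$ we have $\zeta_F'/\zeta_F<0$. Therefore

$$\sum_\varrho\operatorname{Re}\frac1{s_0-\varrho}\ll\mathcal L,\qquad \sum_\varrho|s_0-\varrho|^{-2}\ll\mathcal L^2.$$

By [St, Lemma 3], every zero other than the possible simple real zero $\beta$ satisfies $|1-\varrho|\ge1/(4\mathcal L)$. For these zeros, $|s_0-\varrho|\le5|1-\varrho|$. Evaluating the Hadamard formula and its derivatives at $1$ now gives $g_p\ll(\mathcal L^*)^p$. This proves the first bound of Theorem B.

For the second bound, use Hecke's formula

$$\Lambda(s)=\frac{\lambda}{s(s-1)}+\int_1^\infty\omega(x)\big(x^s+x^{1-s}\big)\frac{dx}{x},\qquad \lambda>0,\ \omega\ge0.$$

With $\eta=1/(2\mathcal L)$, it gives $|t\Lambda(1+t)|\le3\eta\Lambda(1+\eta)$ for complex $|t|\le\eta$. On this disc, therefore,

$$|t\zeta_F(1+t)|\ll\eta\,\zeta_{\mathbb Q}(1+\eta)^d\ll\mathcal L^{d-1}.$$

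By Cauchy's estimate, the Taylor coefficients $u_j$ of $t\zeta_F(1+t)$ satisfy $u_j\ll\mathcal L^{d-1+j}$. Here $u_0=\rho_F$.

A monomial of weight $k\le r$ in the $g_p$ is a polynomial in the $u_j/u_0$, homogeneous of weight $k$ and hence of degree at most $r$. Its product with $\rho_F^r$ is thus $O(\mathcal L^{r(d-1)+k})$. This proves the second bound.

### Optimality

Fix $F$ and $\nu$. Let $\pi_0$ be the partition of $I$ into sets of equal parts. For a large $y$ and a small $\vartheta>0$, put

$$S_0=S_\infty\cup\{v:q_v\le y\},\qquad S_x=S_0\cup\{v:x^{1-\vartheta}<q_v\le x\}.$$

Let $x\to\infty$. For $j\ge2$, the number $\gamma_{j,p}$ for $S_x$ tends to its value for $S_0$. The prime ideal theorem gives $\log|S_x|\sim\log x$ and

$$\gamma_{1,p}\sim(-1)^{p-1}\frac{1-(1-\vartheta)^p}{p}(\log x)^p.$$

Apply (3) to the splitting of $w^{S_x}$ into the terms with $j=1$ and those with $j\ge2$. This gives

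$$\frac{\mathsf T_{w^{S_x}}(I)}{(\log x)^\delta}\longrightarrow\mathcal R\prod_{B\in\pi_0,\ |B|\ge2}\big(\pm\vartheta+O(\vartheta^2)\big),\qquad \mathcal R=\sum_{\pi'\perp\pi_0}\mathsf T_{w^{S_0}}(\pi').$$

It remains to show that $\mathcal R\ne0$ for large $y$. If $r'=1$, then $\mathcal R=1$. Otherwise each term of $\mathcal R$ is a product over edges which project to a hypertree on the set of distinct parts. For such edges, the prime ideal theorem gives

$$w^{S_0}(e)\sim(-1)^{|e|-1}\frac{(\log y)^{|e|-2}}{(e^+-e^-)\,y^{e^+-e^-}}\qquad(y\to\infty).$$

In each term, $\sum(e^+-e^-)\ge n_1-n_r$ and $\sum(|e|-2)=r'-1-\#\{\text{edges}\}$. So the terms with a single edge dominate. They are all equal, and hence $\mathcal R\ne0$ for large $y$. This completes the proof of Theorem B. ∎

### Proof of Corollary C

By [St, Lemma 8], either $1-\beta\gg_d1/\mathcal L$, or $\beta$ is a zero of the zeta function of a quadratic subfield of $F$. Siegel's theorem then gives $\mathcal L^*\ll_{d,\kappa}D^\kappa$ for every $\kappa>0$. If $F$ has no quadratic subfield, we even have $\mathcal L^*\ll_d\mathcal L$, effectively. The bound for $\alpha$ now follows from the first bound of Theorem B.

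With the stated volumes, $\operatorname{vol}(M_\nu)\ll_{n,d}\rho_F^r$. So the bound for $a^G$ follows from the second bound of Theorem B.

For a general Levi subgroup, multiply over the blocks and use $\Sigma_k\Sigma_{k'}\ll\Sigma_{k+k'}$, which follows from the description of $\Sigma_k$ by monomials. The sum of the exponents $\delta$ is at most the semisimple rank. ∎

### Non-unipotent elements

Let $\gamma=\sigma u\in L(F)$ be a Jordan decomposition. By [A86, (8.1)] and [Ma, §10], the coefficient $a^L(\gamma,S)$ vanishes unless $\sigma$ is elliptic in $L$. In that case $L_\sigma=\prod_i\operatorname{Res}_{E_i/F}\mathrm{GL}_{k_i}$. The coefficient is then the product of unipotent coefficients over the fields $E_i$, taken for the sets $S_{E_i}$ of places above $S$. Theorem A thus computes all global coefficients of $\mathrm{GL}_n$.

Suppose that the eigenvalues of $\sigma$ are algebraic integers. In the notation of [Ma], we have $D_{E_i}\le D^n|\operatorname{discr}^{M_1}\sigma|_\infty$. Also $\sigma_p(S_{E_i})\ll\sigma_p(S)$, so $\Sigma_k(S_{E_i})\ll\Sigma_k(S)$. Corollary C therefore gives both bounds of [Ma, Conjecture 10.1], with $|\operatorname{discr}^{M_1}\sigma|_\infty^\kappa$ replaced by $(D\,|\operatorname{discr}^{M_1}\sigma|_\infty)^\kappa$. The factor $D^\kappa$ is the one already present in the unipotent case $\sigma=1$.
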